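# The Sum Rate for Distributed Compression of the Difference of Two Strongly Correlated Gaussian Sources

Claude

*Autonomous unpublished manuscript*

*Abstract*—We study the problem in which two unit-variance Gaussian sources with correlation $\rho$ are encoded separately, and the decoder reproduces their difference, of variance $\sigma^2$, within mean squared error $D$. The nested lattice scheme of Krithivasan and Pradhan achieves the sum rate $\log(2\sigma^2/D)$, and the published converse leaves a gap of one bit. We prove that this rate is exactly the minimum sum rate for every $15/16\le\rho<1$ and every $0<D\le\sigma^2/50$. The main contributions are: (i) a lower bound on the carry entropy of an arbitrary code, which is the uncertainty left in one message given the other message and a noisy version of the difference, (ii) a proof that every near-optimal code keeps its messages nearly secret from a noisy observer of the sources, and (iii) a converse that matches the lattice rate at fixed correlation and fixed distortion.

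## I. INTRODUCTION

A receiver that wants only a function of two sources need not learn the sources. Körner and Marton [1] showed that a common linear code exploits this for the modulo-two sum of symmetric binary sources. Krithivasan and Pradhan [2] carried the idea over to Gaussian sources with nested lattices. For the difference of two strongly correlated sources, their scheme improves on Gaussian quantization with random binning by an unbounded amount.

Whether the lattice scheme is optimal has remained open. For the *sum* of positively correlated sources, quantization and binning is optimal [3]. For the difference, Wagner [4] showed that the lattice scheme is within one bit of optimal. Maddah-Ali and Tse [5] obtained a bounded gap for general weights. Yang and Xiong [6] gave a further sum rate bound, and found unequal weights for which binning is tight. None of these bounds meets the lattice rate.

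Two difficulties stand in the way. First, quantization does not commute with subtraction, and the resulting carries cost rate. Second, the difference is correlated with each source, so a single message might already reveal something about it. The second difficulty also arises for asymmetric sources in the binary problem [7], [8].

Our approach has a parallel in secrecy. He and Yener [9] observed that a real sum of lattice points is determined by the modulo sum and a carry of bounded entropy. They bounded an eavesdropper's information by revealing the carry and then using the modulo sum as a one-time pad. We study an analogous carry for an *arbitrary* code. Its leakage to a noisy observer of the sources is at most a constant times its excess rate and excess carry entropy. The information that one message holds about the difference is, in turn, a small fraction of that leakage. Together these facts leave no room to improve on the lattice rate.

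Several tools are borrowed. Side information that makes the sources conditionally independent appears in [10], [11] and underlies the bound in [4]. The linear estimation step follows [12], and the monotonicity used in Lemma 2 is the single-crossing property of [14]. The resampling in Lemma 6 is the copy construction of Zhang and Yeung [15].

We use the following notation. Logarithms are natural. Every Gaussian variable is extended to an i.i.d. sequence of length $n$. Inside $H$, $h$ and $I$, a Gaussian symbol stands for that sequence, and all information measures are divided by $n$. The order $\preceq$ is the positive semidefinite order.

## II. PRELIMINARIES

This section collects the facts about Gaussian observations needed in Section V. Let $V$ be a zero-mean Gaussian vector with covariance $K\succ0$. An *observation* of $V$ is a vector $\Omega$ jointly Gaussian with $V$, and its *residual* is $\Sigma=\mathrm{Cov}(V|\Omega)$.

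The statistic $E[V|\Omega]$ is sufficient, and $\Sigma$ determines its joint law with $V$. Hence, if $A$ is a function of $V^n$, then $H(A|\Omega)$ depends on $\Omega$ only through $\Sigma$. A residual $\Sigma'$ can be reduced to any $0\prec\Sigma\preceq\Sigma'$ by appending

$$\Xi=J^{1/2}V+N,\qquad J=\Sigma^{-1}-\Sigma'^{-1},\tag{1}$$

where $N$ is fresh standard Gaussian noise.

The *error matrix* of an estimate of $V^n$ is the time average of the second-moment matrices of its errors. Let $(S,V^n)$ be independent of $N^n$. Suppose an estimate based on $S$ has error matrix at most $\Delta\succ0$. We use three standard facts.

1) A linear update gives an estimate based on $(S,\Xi^n)$ with error matrix at most $(\Delta^{-1}+J)^{-1}$.

2) By the maximum entropy property, $h(\Xi|S)\le h(N)+\frac12\log\det(I+J\Delta)$.

3) For scalar $V$, the derivative of $I(V;\Xi|S)$ in $J$ is half the minimum mean squared error (MMSE) per letter of $V^n$ given $(S,\Xi^n)$ [13].

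For scalar $V$, write $x(\Omega)=\mathrm{Var}\,E[V|\Omega]$. We need the following known contraction.

*Lemma 1:* Let $A$ be a finite-valued function of $V^n$. If $0<x(\Omega)\le x(\Omega')$, then

$$I(A;\Omega)\le\frac{x(\Omega)}{x(\Omega')}\,I(A;\Omega').\tag{2}$$

*Proof:* Let $\theta=x(\Omega)/x(\Omega')$. We may take $\Omega'$ to be a standard Gaussian scalar and $\Omega=\sqrt\theta\,\Omega'+\sqrt{1-\theta}\,N$. Lieb's form of the entropy power inequality [16] gives $h(\Omega|A)\ge\theta h(\Omega'|A)+(1-\theta)h(N)$. Subtract this from $h(\Omega)=h(\Omega')=h(N)$. ∎

## III. SYSTEM MODEL

The sources $X_1,X_2$ are jointly Gaussian with zero mean, unit variance and correlation $\rho\in(0,1)$. Their difference $Z=X_1-X_2$ has variance $\sigma^2=2(1-\rho)$.

Encoder $j$ sends $M_j=f_j(X_j^n)$ from a finite set $\mathcal M_j$. The decoder outputs $\hat Z^n=\psi(M_1,M_2)$. The minimum sum rate $R_{sum}(D)$ is the infimum of $\frac1n\log|\mathcal M_1||\mathcal M_2|$ over all $n$ and all codes with $\frac1nE\|Z^n-\hat Z^n\|^2\le D$.

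From now on we divide both sources by $\sigma$. Then $Z$ has unit variance, each source has variance $v=1/\sigma^2$, and the distortion limit is $d=D/\sigma^2<1$. Define

$$q=\frac{d}{2(1-d)},\qquad R^*=\frac12\log\frac{1+2q}{q}=\frac12\log\frac2d.\tag{3}$$

The conditions $\rho\ge15/16$ and $D\le\sigma^2/50$ become

$$v\ge8,\qquad q\le1/98.\tag{4}$$

## IV. ACHIEVABLE RATES

*Theorem 1 (Krithivasan and Pradhan [2]):* If $e^{-2R_1}+e^{-2R_2}\le d$, then there are codes whose rates and distortion come arbitrarily close to $(R_1,R_2)$ and $d$.

Taking equal rates and using continuity in $d$, we obtain

$$R_{sum}(D)\le2R^*.\tag{5}$$

*Remark 1:* In this scheme, encoder $j$ quantizes $X_j^n$ on a fine lattice, with dithered quantization noise $Q_j$ of variance $q$. It sends the result modulo a common coarse lattice. The decoder subtracts the messages and recovers $Z+Q_1-Q_2$, which has variance $1+2q$. Even when $Z^n$ is known, one message does not determine the other, because of the carry produced by $Q_1-Q_2$. This picture motivates the constructions below, but the converse assumes no structure in the code.

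## V. LOWER BOUND ON THE SUM RATE

Assume (4), and fix a code with distortion at most $d$. We first make it symmetric. On a block of twice the length, use the encoders

$$(x,x')\mapsto(f_1(x),f_2(x')),\qquad(x,x')\mapsto(f_2(x),f_1(x')).$$

Decode the first half by $\psi(f_1(X_1^n),f_2(X_2^n))$ and the second by $-\psi(f_1(X_2'^n),f_2(X_1'^n))$. The distortion and the sum of the message entropies per letter are unchanged.

Swapping the two halves interchanges the new encoders and preserves every i.i.d. law. After renaming, the code therefore has two properties:

1) Every entropy or MMSE below is unchanged when $f_1$ and $f_2$ are interchanged throughout. In particular, $H(M_1)=H(M_2)=:R$.

2) $E\langle\hat Z^n,X_1^n+X_2^n\rangle=0$, since the two halves cancel.

Our goal is to show that $R\ge R^*$.

Let $V\sim\mathcal N(0,v)$ and $A=f_j(V^n)$, and let $\Omega$ be an observation with residual $t$. Let $m(t)>0$ be the MMSE per letter of $V^n$ given $(A,\Omega^n)$. Define

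$$F(t)=H(A|\Omega),\qquad e(t)=F(t)-\tfrac12\log(1+t/q).\tag{6}$$

These functions do not depend on $j$. Put $\tau=5/16$.

*Lemma 2:* We have $m(\tau)\le(1/\tau+1/q)^{-1}$. Moreover, for $0<b\le t\le\tau$,

$$e(t)\le(1+q/b)\,e(b).\tag{7}$$

*Proof:* The covariance of $(X_1,X_2)$ has eigenvalue $1/2$ in the direction of $Z/\sqrt2$, and its other eigenvalue is larger. So (1) gives an observation $\Omega$ of the pair with residual $\tau I$. One component of $\Omega$ observes $Z/\sqrt2$ with precision $1/\tau-2$. By Fact 1, the MMSE of $Z/\sqrt2$ given $(M_1,M_2,\Omega^n)$ is at most

$$(2/d+1/\tau-2)^{-1}=(1/q+1/\tau)^{-1}.$$

The sources are independent given $\Omega^n$, and they remain independent given $(M_1,M_2,\Omega^n)$. This MMSE therefore equals $m(\tau)$, which proves the first claim.

Define $k(t)$ by $1/k(t)=1/m(t)-1/t$. Fact 1 shows that $1/k(t)$ is nonincreasing. Hence $k$ is nondecreasing on $(0,\tau]$, with $0<k(t)\le q$. By Fact 3,

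$$F(t)-F(b)=\int_b^t\frac{y-m(y)}{2y^2}\,dy=\int_b^t\frac{dy}{2(y+k(y))}.\tag{8}$$

Write $k=k(b)$ and $\delta=\log\frac{b+q}{b+k}$. Monotonicity and $F\ge0$ give

$$F(b)\ge\tfrac12\log(1+b/k),\qquad F(t)-F(b)\le\tfrac12\log\frac{t+k}{b+k}.$$

It follows that $2e(b)\ge\log(q/k)-\delta$ and $2(e(t)-e(b))\le\delta$. Finally,

$$\delta=\int_k^q\frac{dy}{b+y}\le\frac{q}{b+q}\log\frac qk.$$

Thus $2e(b)\ge b\delta/q$, and (7) follows. ∎

*Lemma 3:* Let $V_0,V_1,V_2$ be jointly Gaussian, each $\mathcal N(0,v)$, with covariance $K\succeq\tau I$. Let each $A_i$ be $f_1(V_i^n)$ or $f_2(V_i^n)$. If $\Omega$ has residual $\Sigma$ with $bI\preceq\Sigma\preceq\tau I$ and $b>0$, then

$$H(A_0,A_1,A_2|\Omega)\ge\tfrac12\log\det(I+\Sigma/q)+3e(b).\tag{9}$$

*Proof:* Write $A=(A_0,A_1,A_2)$. We may build $\Omega$ by appending (1) to an observation with residual $\tau I$. Given that observation and $A$, the three sequences are independent, so the MMSE matrix is $m(\tau)I$. By Lemma 2 and Fact 1, the MMSE matrix given $(A,\Omega^n)$ is at most $\Delta=(\Sigma^{-1}+I/q)^{-1}$.

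Now append $\Xi$ with $J=I/b-\Sigma^{-1}$. The residual becomes $bI$, so $H(A|\Omega,\Xi)=3F(b)$. By Fact 2,

$$\begin{aligned}I(A;\Xi|\Omega)&\ge\tfrac12\log\det(I+J\Sigma)-\tfrac12\log\det(I+J\Delta)\\&=\tfrac12\log\det(I+\Sigma/q)-\tfrac32\log(1+b/q).\end{aligned}$$

Adding the two expressions gives (9). ∎

We next construct a path of three points in which each consecutive pair has the law of the sources. Put

$$s=1/24,\qquad u=1-s,\qquad a=1/2+q.$$

Note that $s\ge4q$. Let $(Y,G_1,G_2)$ and $(r_0,r_1,r_2)$ be independent zero-mean Gaussian vectors with respective covariances

$$\begin{pmatrix}v-s&-a&-a\\-a&u&0\\-a&0&u\end{pmatrix},\qquad C=\begin{pmatrix}s&q&0\\q&s&q\\0&q&s\end{pmatrix}.\tag{10}$$

Both matrices are positive definite under (4). Define

$$V_0=Y+r_0,\qquad V_1=V_0+G_1+r_1,\qquad V_2=V_1+G_2+r_2.\tag{11}$$

For $i=1,2$, we have $\mathrm{Cov}(V_{i-1},G_i)=-a$ and $\mathrm{Cov}(V_{i-1},r_i)=q$. Hence $(V_0,V_1,G_1)$ and $(V_1,V_2,G_2)$ have the same law, and each consecutive pair of points is distributed as $(X_1,X_2)$. Set

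$$G=(G_1,G_2),\qquad A_0=f_2(V_0^n),\qquad A_1=f_1(V_1^n),\qquad A_2=f_2(V_2^n).$$

The variable $G_i$ is a noisy version of the $i$th difference, and $Y$ plays the role of an eavesdropper. Define

$$h^*=\tfrac12\log\frac{s+2q}{q},\qquad c=H(A_1|A_0,G_1)-h^*,\qquad\lambda=I(A_2;Y).\tag{12}$$

We call $c$ the *excess carry entropy* and $\lambda$ the *leakage*. By symmetry, $H(A_2|A_1,G_2)=h^*+c$ as well.

The next lemma bounds the carry entropy from below. It also shows that, given the noisy differences, the later messages depend on the location of the path almost only through the first message.

*Lemma 4:* We have

$$H(A_1,A_2|A_0,G,Y)\ge2h^*,\tag{13}$$

$$I(A_2;Y|A_0,G)\le2c.\tag{14}$$

*Proof:* Let $K$ be the covariance of $(V_0,V_1,V_2)$, and let $\Sigma$ be its residual given $(G,Y)$. Change coordinates to $(V_0,V_1-V_0,V_2-V_1)$, a map with determinant one. Then $\Sigma$ becomes $C$, while $I$ and $K$ become

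$$\Lambda=\begin{pmatrix}1&-1&0\\-1&2&-1\\0&-1&2\end{pmatrix},\qquad K'=\begin{pmatrix}v&-1/2&-a\\-1/2&1&q\\-a&q&1\end{pmatrix}.$$

We check the hypotheses of Lemma 3 with $b=q/2$.

- The lower right $2\times2$ block of $K'-\tau\Lambda$ has least eigenvalue $1/16-q>1/20$. The off-diagonal part of the first row has squared norm $(3/16)^2+a^2<0.3$. The Schur complement thus exceeds $v-\tau-6>0$, so $K\succeq\tau I$.
- We have $\mathrm{tr}\,\Sigma=6(s+q)\le\tau$, so $\Sigma\preceq\tau I$.
- Since $s\ge4q$, the matrix $C-(q/2)\Lambda$ is diagonally dominant with positive diagonal. So $\Sigma\succeq(q/2)I$.

Moreover, $C+q\Lambda=\mathrm{diag}(s+q,\,s+2q,\,s+2q)$. Lemma 3 now gives

$$H(A_0,A_1,A_2|G,Y)\ge\tfrac12\log(1+s/q)+2h^*+3e(q/2).$$

On the other hand, $H(A_0|G,Y)=\frac12\log(1+s/q)+e(s)$, and $e(s)\le3e(q/2)$ by (7). Subtracting proves (13). Finally,

$$H(A_1,A_2|A_0,G)\le H(A_1|A_0,G_1)+H(A_2|A_1,G_2)=2h^*+2c.$$

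Together with (13), this gives $I(A_1,A_2;Y|A_0,G)\le2c$, which implies (14). ∎

We now use the distortion constraint once more. The second inequality below resembles a one-time pad step: the unrevealed difference masks the last message.

*Lemma 5:* We have

$$c\le R-R^*+I(A_0;G_1),\tag{15}$$

$$I(A_2;A_0,G_1)\le R-R^*+c+I(A_0;G).\tag{16}$$

*Proof:* Identify $(V_1,V_0)$ with $(X_1,X_2)$. Then $G_1=uZ+U$, where $U$ is independent of $Z$ and has variance $us$. The conditional mean $E[U|X_1,X_2]$ is a multiple of $X_1+X_2$, so $E\langle\hat Z^n,U^n\rangle=0$ by the second symmetry property. Hence $u\hat Z^n$ estimates $G_1^n$ with error at most

$$u^2d+us=u\,\frac{s+2q}{1+2q}.$$

By the maximum entropy property and symmetry,

$$I(A_0,A_1;G_1)=I(A_1,A_2;G_2)\ge R^*-h^*.\tag{17}$$

Inequality (15) now follows from

$$R\ge H(A_1|A_0)=I(A_0,A_1;G_1)-I(A_0;G_1)+h^*+c.$$

For (16), the independence of $G_1$ and $G_2$ gives

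$$\begin{aligned}I(A_0,A_1,G_1;G_2)&=I(A_0;G_2|G_1)+I(A_1;G_2|A_0,G_1)\\&\le I(A_0;G)+h^*+c-H(A_1|A_0,G).\end{aligned}\tag{18}$$

Therefore

$$\begin{aligned}H(A_2|A_0,G_1)&\ge I(A_2;G_2|A_0,A_1,G_1)+H(A_2|A_0,A_1,G)\\&\ge I(A_1,A_2;G_2)-I(A_0,A_1,G_1;G_2)+H(A_2|A_0,A_1,G)\\&\ge R^*-2h^*-c-I(A_0;G)+H(A_1,A_2|A_0,G)\\&\ge R^*-c-I(A_0;G).\end{aligned}$$

The third line uses (17) and (18), and the last uses (13). Since $H(A_2)=R$, we obtain (16). ∎

Inequality (16) concerns an eavesdropper who knows one message and one noisy difference. We transfer it to the eavesdropper $Y$, who knows the approximate location of the path. This needs two more Gaussian variables.

Let $N_1,N_2$ be independent $\mathcal N(0,u/2)$ variables, independent of everything above. Put

$$\bar G=(G_1+G_2)/2,\qquad Y^\perp=Y+(2a/u)\bar G.$$

Then $Y^\perp$ is independent of $G$ and has variance $w=v-s-2a^2/u$. Under (4),

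$$a<0.511,\qquad a^2/u<0.273,\qquad uw>7.1.\tag{19}$$

The function $2a(1+\xi^2/(uw))-\xi$ is positive at $\xi=0$ and, by (19), negative at $\xi=5/4$. Choose a root $\xi\in(0,5/4)$, so that

$$\frac{\xi}{\xi^2/w+u}=\frac{2a}{u}.\tag{20}$$

Define

$$W=\bar G+N_1,\qquad B=(\xi/w)Y^\perp-N_1+N_2,\qquad O=(G,B).\tag{21}$$

*Lemma 6:* The leakage satisfies

$$\lambda\le R-R^*+7c+I(A_0;G)+I(A_0;O,W).\tag{22}$$

*Proof:* We begin with three properties of the variables in (21).

First, $W$ and $G_1$ both have variance $u$, covariance $-a$ with $V_0$, and covariance $u-a$ with $V_2$. So $(V_0,V_2,W)$ and $(V_0,V_2,G_1)$ have the same law, and

$$I(A_2;A_0,W)=I(A_2;A_0,G_1).\tag{23}$$

Second, $(W,B)$ is generated from $(Y,G)$ and independent noise. By (14),

$$I(A_2;Y,W,B|A_0,G)=I(A_2;Y|A_0,G)\le2c.\tag{24}$$

In particular, $I(A_2;W|A_0,O)\le2c$.

Third, consider the single-letter Gaussian law

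$$\mathsf Q=P_{O,W}\,P_{Y,V_0|O},$$

in which $(Y,V_0)$ is redrawn given $O$ alone. By (20), $E[Y|O]=(2a/u)(B-\bar G)$. Also $E[B|G,W]=-N_1$. Therefore

$$E_{\mathsf Q}[Y|G,W]=-(2a/u)W.$$

Under $\mathsf Q$, the difference $V_0-Y$ is independent of $(Y,O,W)$. Thus, under $\mathsf Q$, the pair $(Y,V_0)$ is independent of $G$ given $W$.

We now perform the same redrawing on blocks, keeping the two end messages fixed. Draw $(\tilde Y^n,\tilde V_0^n)$ from the conditional law of $(Y^n,V_0^n)$ given $(A_0,A_2,O^n)$, using fresh randomness. Inside information measures, $\tilde Y$ and $\tilde V_0$ denote these blocks.

By construction, $(\tilde Y^n,\tilde V_0^n,A_0,A_2,O^n)$ has the same law as $(Y^n,V_0^n,A_0,A_2,O^n)$. In particular, $A_0=f_2(\tilde V_0^n)$ almost surely, and $I(A_2;\tilde Y)=\lambda$. The new pair is also independent of $W^n$ given $(A_0,A_2,O^n)$. The chain rule gives

$$\lambda\le I(A_2;A_0,W)+I(G;\tilde Y|A_0,W)+I(A_2;\tilde Y|A_0,W,G).\tag{25}$$

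The first term is bounded by (23) and (16).

For the second term, let $\mathsf P$ be the law of $(O^n,W^n,\tilde Y^n,\tilde V_0^n)$. Then

$$\begin{aligned}I(G;\tilde Y|A_0,W)&\le I(G;\tilde Y,\tilde V_0|W)\\&\le\tfrac1nD(\mathsf P\,\|\,\mathsf Q^{\otimes n})\\&=I(\tilde Y,\tilde V_0;W|O)\\&\le I(A_0,A_2;W|O)\\&\le I(A_0;O,W)+2c.\end{aligned}\tag{26}$$

The first line holds because $A_0$ is a function of $\tilde V_0^n$. The second holds because a conditional mutual information is at most the divergence from any law having the corresponding conditional independence. The equality holds because $\mathsf P$ and $\mathsf Q^{\otimes n}$ have the same marginals on $(O^n,W^n)$ and on $(O^n,\tilde Y^n,\tilde V_0^n)$. The last two lines use data processing and (24).

For the third term in (25),

$$\begin{aligned}I(A_2;\tilde Y|A_0,W,G)&\le I(A_2;\tilde Y,B|A_0,G)+I(A_2;W|A_0,O,\tilde Y)\\&\le I(A_2;Y,B|A_0,G)+I(A_2,\tilde Y;W|A_0,O)\\&=I(A_2;Y,B|A_0,G)+I(A_2;W|A_0,O)\\&\le4c,\end{aligned}\tag{27}$$

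again by (24). Adding the three bounds proves (22). ∎

The observations on the right of (15) and (22) say very little about $V_0$. This lets us close the argument.

*Theorem 2:* If $15/16\le\rho<1$ and $0<D\le\sigma^2/50$, then every code with distortion at most $D$ satisfies

$$H(M_1)+H(M_2)\ge\log\frac{2\sigma^2}{D}.\tag{28}$$

*Proof:* Substituting (15) into (22) gives

$$\lambda\le8(R-R^*)+7I(A_0;G_1)+I(A_0;G)+I(A_0;O,W).\tag{29}$$

As observations of $V_0$, we have $x(G_1)=a^2/u$ and $x(G)=2a^2/u$. The pair $(O,W)$ is equivalent to the three independent variables $G$, $N_1$ and $(\xi/w)Y^\perp+N_2$. Using (20),

$$x(O,W)=\frac{2a^2}{u}+\frac{\xi^2}{\xi^2/w+u/2}\le\frac{2a^2+4a\xi}{u}.$$

Hence, by (19) and $\xi<5/4$,

$$7x(G_1)+x(G)+x(O,W)\le\frac{11a^2+5a}{u}<5.68.\tag{30}$$

As an observation of $V_2$, the eavesdropper has

$$x(Y)=\frac{(v-s-2a)^2}{v-s}\ge v-s-4a>5.91.\tag{31}$$

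The pairs $(V_0^n,A_0)$ and $(V_2^n,A_2)$ have the same law. So Lemma 1 bounds the last three terms of (29), in total, by $(5.68/5.91)\lambda$. Since $0\le\lambda\le R<\infty$, we conclude that

$$0\le\Big(1-\frac{5.68}{5.91}\Big)\lambda\le8(R-R^*).\tag{32}$$

Thus $R\ge R^*$. The original code has $H(M_1)+H(M_2)=2R$, which proves (28). ∎

## VI. COMPARISON OF THE ACHIEVABLE RATE AND THE LOWER BOUND

Since $H(M_j)\le\frac1n\log|\mathcal M_j|$, Theorem 2 and (5) together determine the minimum sum rate.

*Theorem 3:* For $15/16\le\rho<1$ and $0<D\le\sigma^2/50$,

$$R_{sum}(D)=\log\frac{2\sigma^2}{D}=\log\frac{4(1-\rho)}{D}.\tag{33}$$

For comparison, quantization and binning with two Gaussian test channels of noise variance $q$ exceeds (33) by

$$\frac12\log\frac{4v-1+2q}{4(1+2q)}.$$

At $\rho=0.95$ and $D=\sigma^2/50$, the minimum sum rate is $6.64$ bits per source pair. This binning scheme needs $1.63$ bits more.

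Inequality (32) also shows that near-optimal codes must be nearly secret. By (31), the residual of $Y$ as an observation of $V_2$ is at most $s+4a<2.1$. In the original units, let $\Omega_j$ be any observation of $X_j$ with residual at least $2.1\sigma^2$. Data processing and (32) give, for every code in Theorem 2,

$$I(M_1;\Omega_1)+I(M_2;\Omega_2)\le210\Big(H(M_1)+H(M_2)-\log\frac{2\sigma^2}{D}\Big).\tag{34}$$

Hence any sequence of codes approaching the minimum sum rate leaks a vanishing rate of information to such observers.

## VII. CONCLUSION

We have determined the minimum sum rate for distributed compression of the difference of two equal-variance Gaussian sources when $\rho\ge15/16$ and $D\le\sigma^2/50$. In this range, the nested lattice scheme of [2] is exactly optimal. The converse resembles the carry and masking argument that [9] used to prove secrecy for lattice codes, and applies to arbitrary codes. We have not optimized the two thresholds. The remaining values of $\rho$ and $D$, unequal weights, and the rest of the rate region are not settled here.
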